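\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Einstein metrics on spheres]{\bf Non-round Einstein metrics on spheres in almost every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Non-round Einstein metrics are known on all spheres of odd dimension $n\geq5$, whereas the known examples in even dimensions stop at $n=12$. We construct such metrics on $S^{km-1}$ for every large $k$ and every $m$ that is large in terms of $k$. These dimensions have density one, so that almost every even-dimensional sphere carries a non-round Einstein metric. The metrics are modelled on a one-dimensional profile, which is found by shooting and is shown to be nondegenerate by Sturm's oscillation theory. The profile is continued to finite dimensions by means of estimates for the Einstein--Weyl equation that are independent of the dimension. The proof uses no computer assistance.
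\end{abstract}

\maketitle

\section{Introduction}

We study the Einstein equation
\begin{equation}\label{einstein}
\Ric(g)=\lambda g,
\end{equation}
where $g$ is a smooth Riemannian metric on the standard sphere $S^n$ and $\lambda\in\R$. It is a classical problem to decide in which dimensions (\ref{einstein}) has a solution that is not {\em round}, that is, not of constant curvature; see \cite{Besse} for the background.

In odd dimensions, homogeneous examples were found in \cite{Jensen,BK} and classified in \cite{Ziller}, and Sasakian geometry provides examples for every odd $n\geq5$ \cite{BGK,LST}. Neither method applies to even $n$, where progress has relied on metrics of cohomogeneity one. B\"ohm \cite{Bohm} constructed infinitely many Einstein metrics on $S^n$ for $5\leq n\leq 9$ by exploiting the oscillation of solutions around a singular Einstein metric. Further examples on $S^6$ and $S^8$ were obtained in \cite{FH,Chi}. For $n\geq10$, B\"ohm's singular solution is no longer oscillatory. The case $n=10$ was settled by Nienhaus and Wink \cite{NW}, and the case $n=12$ by Buttsworth and Hodgkinson \cite{BH} with computer assistance. As far as we know, no example has been found in any even dimension $n\geq14$.

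{\em Our aim is to show that non-round Einstein metrics exist on even-dimensional spheres of arbitrarily large dimension.} We write $\R^{n+1}=(\R^m)^k$ and let $G:=O(m)^k\rtimes S_k$ act by rotating and permuting the $k$ blocks.

\begin{theorem}\label{theorem-main}
There exists $k_0$ with the following property. For every $k\geq k_0$ there exists $m_0(k)$ such that, for every $m\geq m_0(k)$, the sphere $S^{km-1}$ carries a smooth $G$-invariant Einstein metric with $\lambda>0$ which is not round.
\end{theorem}

The dimension $km-1$ is even whenever $k$ and $m$ are odd. Varying $k$ gives the following result.

\begin{theorem}\label{theorem-density}
The even integers $n$ for which $S^n$ carries a non-round Einstein metric have natural density one among all even integers.
\end{theorem}

\begin{remark}
We do not reach every large dimension. For instance, nothing is claimed if $n+1$ is prime, because the permutation symmetry is essential in Lemma \ref{lem-linear}. We do not estimate $k_0$ and $m_0(k)$.
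\end{remark}

Let us outline the construction. If $m\gg k\gg1$, the volume of the round sphere with $\Ric=g$ concentrates near a $G$-invariant, almost minimal hypersurface whose second fundamental form has squared norm close to $3$. We look for a metric which, at arc length $s$, passes through the parallel hypersurface at distance $t(s)$, rescaled so that its volume is proportional to $e^{-\int\psi\,ds}$. In the limit, (\ref{einstein}) becomes
\begin{equation}\label{ode}
\psi'=1+3(t')^2,\qquad t''-\psi t'+4t=0,\qquad s\in\R.
\end{equation}
The round metric corresponds to $(t,\psi)=(s,4s)$. There is also the limiting solution $(t,\psi)=(0,s)$, whose linearized operator $-\partial_s^2+s\partial_s-4$ has Morse index four.

We treat (\ref{ode}) by shooting and Sturm's theory, which Pelinovsky and Sobieszek \cite{PS} use in a similar spirit in the non-oscillatory regime of the Gross--Pitaevskii equation. There, the finite number of oscillations at a limiting solution is transferred to a shooting family. Zero eigenvalues are excluded by showing that no solution of the linearized equation is admissible at both ends, and the index is read off from Sturm's theorem. Here, the oscillations at the limiting solution yield a profile $t$ with three zeros, and two Sturm counts show that this profile is nondegenerate.

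The group $G$ has cohomogeneity $k-1$, so the passage to finite dimensions involves a system of partial differential equations. Two devices make it possible. First, we solve the weaker Einstein--Weyl equation, in which the unstable conformal mode can be damped freely. A theorem of Gauduchon and Tod then forces the solution to be conformally Einstein. Second, the reduced system acquires an $O(k-1)$ symmetry as $m\to\infty$, which turns $L^2$ estimates into pointwise estimates with constants independent of $k$.

\begin{remark}
Counting finitely many oscillations around a singular solution also underlies \cite{NW}. For minimal hyperspheres it goes back to \cite{HS,Tomter}, and our profile is an intrinsic analogue of the curves used there. The odd-dimensional case of that problem has recently been settled in \cite{QWZ}. The appearance of weighted geometry in warped products with large fibres is classical \cite{Lott}; see \cite{Zhang} for a recent use in minimal submanifold theory. The maximum principle for the squared norm of the perturbation in DeTurck's gauge is borrowed from Ricci flow \cite{Shi,SSS}.
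\end{remark}

Section \ref{sec-prel} collects the preliminary material. Sections \ref{sec-profile} and \ref{sec-metric} analyze the linearized operators at the profile and at the approximate metric. Theorems \ref{theorem-main} and \ref{theorem-density} are proved in Section \ref{sec-proofs}.

\section{Preliminary results}\label{sec-prel}

The profile is given by the following proposition, which is proved in Appendix \ref{appendix}.

\begin{proposition}\label{prop-profile}
System (\ref{ode}) has an odd solution $(t,\psi)$ on $\R$ such that $p:=t'$ and $q:=t''$ satisfy $-1<p(0)<0$, $0<q<\frac45$ on $(0,\infty)$, and
\begin{equation}\label{decay}
1-p=\mathcal O(s^{-4/3}),\qquad q=\mathcal O(s^{-7/3})\qquad\text{as } s\to+\infty.
\end{equation}
\end{proposition}

In particular, $q$, $p$, and $t$ have exactly one, two, and three zeros, respectively. We set
$$
w(s):=e^{-\int_0^s\psi},\qquad \Delta_w:=\partial_s^2-\psi\,\partial_s,
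$$
and denote by $L^2_w$ and $H^1_w$ the spaces defined by the measure $w\,ds$. Differentiating (\ref{ode}) gives
\begin{equation}\label{ode-p}
\Delta_wp+3p(1-p^2)=0.
\end{equation}
Since $\psi'\geq1$, the measure $w\,ds$ satisfies the Poincar\'e inequality and $H^1_w$ embeds compactly in $L^2_w$.

Next we describe invariant tensors. Norms of tensors are Hilbert--Schmidt norms unless stated otherwise. For symmetric two-tensors $u,v$ and a curvature tensor $\mathcal R$ we write
$$
(u\wedge v)_{iajb}=u_{ij}v_{ab}+u_{ab}v_{ij}-u_{ib}v_{aj}-u_{aj}v_{ib},\qquad
\mathcal R[u]_{ij}=\mathcal R_{iajb}u^{ab}.
$$
The sign convention is such that the unit sphere has $\Rm=\frac12g\wedge g$.

Let $N:=m-1\geq2$. The principal orbits of $O(m)^k$ fill $B\times(S^N)^k$, where $B$ is an open simplex of dimension $k-1$. By Schur's lemma, every $O(m)^k$-invariant metric has the form
\begin{equation}\label{warped}
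g=\gamma+\sum_{i=1}^kNe^{2y_i/\sqrt N}g_{S^N},
\end{equation}
where $\gamma$ is a metric on $B$ and $y:B\to\R^k$. Let $e_i$ be the $i$-th term of the sum divided by $\sqrt N$, so that $|e_i|=1$. Put $f:=-\sqrt N\sum_iy_i$ and $\Delta_f:=\Delta_\gamma-\nabla_{\nabla f}$. The volume measure of $g$ projects to a multiple of $e^{-f}d\mathrm{vol}_\gamma$. The standard formulas for warped products read
\begin{align}
\Rm&=\Rm_\gamma-\sum_i\Big(\nabla^2y_i+\frac{dy_i^2}{\sqrt N}\Big)\wedge e_i
+\frac12\sum_{i,l}\Big(\delta_{il}e^{-2y_i/\sqrt N}-\nabla y_i\cdot\nabla y_l\Big)e_i\wedge e_l,\label{rm}\\
\Ric&=\Ric_\gamma+\nabla^2f-\sum_idy_i^2+\sum_i\Big(\frac{N-1}{\sqrt N}e^{-2y_i/\sqrt N}-\Delta_fy_i\Big)e_i.\label{ric}
\end{align}
An $O(m)^k$-invariant symmetric two-tensor has the form $u=u_B+\sum_iv_ie_i$, where $u_B$ is a tensor on $B$ and $v:B\to\R^k$. It satisfies $|u|^2=|u_B|^2+|v|^2$ and
\begin{equation}\label{grad}
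|\nabla u|^2=|\nabla u_B|^2+|\nabla v|^2+2\sum_i\Big|u_B(\nabla y_i)-\frac{v_i}{\sqrt N}\nabla y_i\Big|^2.
\end{equation}
All derivatives on the right-hand sides of (\ref{rm})--(\ref{grad}) are taken on $(B,\gamma)$.

Finally, a metric $g$ and a one-form $\theta$ satisfy the Einstein--Weyl equation if
\begin{equation}\label{ew}
\Ric(g)-(n-2)\big(\operatorname{Sym}\nabla\theta-\theta\otimes\theta\big)=\lambda g
\end{equation}
for some {\em function} $\lambda$. This condition is preserved by the change $(g,\theta)\mapsto(e^{2\varphi}g,\theta-d\varphi)$. We use two known results for closed connected manifolds of dimension $n\geq3$. By \cite{Gauduchon}, there is a function $\varphi$, unique up to a constant, for which $\theta-d\varphi$ is co-closed with respect to $e^{2\varphi}g$. By \cite{Tod} (see also \cite{CP}), if (\ref{ew}) holds and $\theta$ is co-closed, then $\theta$ is dual to a Killing field.

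\begin{proposition}\label{prop-ew}
If a $G$-invariant pair $(g,\theta)$ on $S^n$ satisfies (\ref{ew}), then $g$ is conformal to a $G$-invariant Einstein metric with positive Einstein constant.
\end{proposition}

\begin{proof}
The function $\varphi$ is $G$-invariant by uniqueness, so we may assume that $\theta$ is dual to a $G$-invariant Killing field $K$. The stabilizer of a point $(x_1,0,\dots,0)$ contains $O(m-1)\times O(m)^{k-1}$. This group acts on the tangent space $\R^{m-1}\oplus(\R^m)^{k-1}$ with nontrivial, pairwise inequivalent, absolutely irreducible summands. Hence it fixes no nonzero vector and commutes with no nonzero skew-symmetric map. Thus $K$ and $\nabla K$ vanish at this point, and $K\equiv0$. By the contracted Bianchi identity, $\lambda$ is constant. It is positive by Bochner's theorem, since the isometry group contains $SO(m)$.
\end{proof}

\section{Linearization at the profile}\label{sec-profile}

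The following lemma shows that translation in $s$ gives the only admissible solution of the linearization of (\ref{ode}).

\begin{lemma}\label{lem-sturm}
Suppose that
\begin{equation}\label{lin-ode}
\dot\psi'=6p\,\dot t',\qquad \Delta_w\dot t+4\dot t=p\,\dot\psi,
\end{equation}
and that $\dot t'$ and $q\dot\psi$ belong to $L^2_w$. Then $(\dot t,\dot\psi)$ is a constant multiple of $(p,\psi')$.
\end{lemma}

\begin{proof}
Put $\Theta:=\psi'=1+3p^2$. With $\psi$ as the independent variable, (\ref{ode-p}) becomes
$$
(p+p^3)_{\psi\psi}-\psi\,p_\psi+F(p)=0,\qquad F(p):=\frac{3p(1-p^2)}{1+3p^2}.
$$
The variation of $p+p^3$ at fixed $\psi$ is $V:=\Theta\dot t'-q\dot\psi\in L^2_w$. Linearizing and returning to the variable $s$, we obtain $\mathcal NV=0$, where
$$
\mathcal NV:=\frac1w\Big(\frac w\Theta V'\Big)'+\Big(\frac{6\psi pq}{\Theta^2}+F'(p)\Big)V.
$$
The potential is bounded by (\ref{decay}). Therefore $\mathcal N$ is essentially self-adjoint in $L^2_w$, with simple eigenvalues $\nu_0>\nu_1>\cdots$. By Sturm's oscillation theorem \cite{Simon}, the eigenfunction for $\nu_j$ has exactly $j$ zeros. Using $q'=\psi q-\Theta F(p)$, $q=\psi p-4t$, and $pF'-F=-24p^3/\Theta^2$, we find
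\begin{equation}\label{two-counts}
\mathcal Nq=q,\qquad \mathcal Np+\frac{24D}{\Theta^2}\,p=0,\qquad D:=p^2-tq.
\end{equation}

The function $D$ is even and bounded, and we claim that it is positive. Let $s_2$ be the positive zero of $t$. On $[0,s_2]$ we have $tq\leq0$, and $p$ and $tq$ do not vanish simultaneously. On $(s_2,\infty)$ we have $(wD)'=-w\,tp\,\Theta<0$, while $wD\to0$ at infinity. This proves the claim.

Since $q$ has one zero, (\ref{two-counts}) gives $\nu_1=1$. Since $p$ has two zeros, $0$ is the third eigenvalue of $\mathcal N+24D/\Theta^2$, so that $\nu_2<0$ by the min-max principle. Hence $V=0$. It follows that $(\dot\psi/\Theta)'=6pV/\Theta^2=0$, so $\dot\psi=c\psi'$ and $\dot t=cp+c'$ for constants $c,c'$. The second equation in (\ref{lin-ode}) yields $c'=0$.
\end{proof}

In DeTurck's gauge, the linearized problem will appear with the matrix potential
\begin{equation}\label{potential}
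\mathsf P:=\begin{pmatrix}-6p^2&-2\sqrt3\,q\\-2\sqrt3\,q&4-6p^2\end{pmatrix}.
\end{equation}

\begin{lemma}\label{lem-kernel}
The eigenvalues of $\mathsf P(s)$ are smaller than $\frac{11}2$. The equation $\Delta_wz+\mathsf Pz=0$ has no nonzero solution in $H^1_w(\R,\R^2)$.
\end{lemma}

\begin{proof}
The larger eigenvalue is $2-6p^2+\sqrt{4+12q^2}$, and $|q|<\frac45$. This gives the first claim.

Write a solution as $z=(2\xi',2\sqrt3\beta)$, where $\xi\in L^2_w$ by the Poincar\'e inequality. Then
$$
\Delta_w(\xi')=6p^2\xi'+6q\beta,\qquad \Delta_w\beta+(4-6p^2)\beta=2q\xi'.
$$
These equations and (\ref{ode-p}) show that
$$
\dot t:=\beta-p\xi,\qquad\dot\psi:=6p\beta-\Delta_w\xi-\psi'\xi
$$
solve (\ref{lin-ode}). Since $\psi q$ is bounded, Lemma \ref{lem-sturm} applies. After adding a constant to $\xi$, we have $\dot t=\dot\psi=0$, that is,
\begin{equation}\label{gauge}
\beta=p\xi,\qquad(-\Delta_w+\psi')\xi=2\xi.
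\end{equation}

Let $0=\lambda_0<\lambda_1<\cdots$ be the eigenvalues of $-\Delta_w=\partial_s^*\partial_s$. The eigenvalues of $-\Delta_w+\psi'=\partial_s\partial_s^*$ are $\lambda_1,\lambda_2,\dots$. Since $\psi'>1$ almost everywhere, the min-max principle gives $\lambda_{j+1}>\lambda_j+1$. The function $t$ is an eigenfunction of $-\Delta_w$ with three zeros, so $\lambda_3=4$. Hence $\lambda_1<2<\lambda_2$, and (\ref{gauge}) implies $\xi=\beta=0$.
\end{proof}

\section{Linearization at the approximate metric}\label{sec-metric}

The approximate metric depends on a cutoff length $L$. We say that a statement holds for {\em admissible} parameters if it holds for $L\geq L_0$, $k\geq k_0(L)$, and $m\geq m_0(L,k)$. We write $o_m(1)$ for quantities that tend to zero as $m\to\infty$ with all other parameters fixed. We write $o(1)$ for quantities that tend to zero as first $m\to\infty$ and then $k\to\infty$, with $L$ fixed. Constants $C$ are independent of $L$, $k$, and $m$.

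Let $g_0$ be the round metric on the sphere $|x|^2=n-1$, so that $\Ric(g_0)=g_0$. Define coordinates $Y$ on $B$ by
$$
|x_i|^2=\frac{n-1}k+2\sqrt N\,Y_i,\qquad Y\in\mathbf 1^\perp\subset\R^k,\qquad\mathbf 1:=(1,\dots,1).
$$
By Taylor expansion, the data of $g_0$ in (\ref{warped}) satisfy
$$
\gamma_0\to|dY|^2,\qquad y_0\to Y,\qquad f_0\to|Y|^2+\mathrm{const}\qquad\text{as } m\to\infty,
$$
smoothly on compact sets of $\mathbf 1^\perp$. The mean value of $|Y|^2$ over the sphere is at most $k$, because the variance of $|x_i|^2$ is at most $2m$.

Set $\chi:=-\log w-2t^2$, so that $\chi'=\psi(1-p^2)+pq$ and $\chi''=1-p^2-4tq$. By (\ref{decay}), there is $s_0\in\R$ such that $t-(s-s_0)=\mathcal O(s^{-1/3})$ as $s\to+\infty$. Moreover, $\chi^{(j)}=\mathcal O(s^{2/3-j})$ for $j\leq2$, while $tq'$ and $\chi'''$ are bounded. Fix an even cutoff function $\zeta$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Let $t_L$ be the odd function given for $s\geq0$ by
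$$
t_L:=s-s_0+\zeta(s/L)(t-s+s_0),
$$
and put $\chi_L:=\zeta(s/L)\chi$ and $\psi_L:=4t_Lt_L'+\chi_L'$. Then $(t_L,\psi_L)=(t,\psi)$ on $[-L,L]$. The bounds above give $|\psi_L-4s|\leq C$ and
\begin{equation}\label{cut-error}
|\psi_L'-1-3t_L'^2|+|t_L''-\psi_Lt_L'+4t_L|\leq CL^{-1/3}.
\end{equation}
The derivatives of both expressions in (\ref{cut-error}) are bounded by $C$.

Let $r_*:=\sqrt{(k-2)/2}$ and $\rho:=r_*+t_L(s)$, and define $\Phi(s,\omega):=\rho\,\omega$ for $\omega$ in the unit sphere $S^{k-2}$ of $\mathbf 1^\perp$. We remove from $B$ the set $\big||Y|-r_*\big|<2L-s_0$ and insert the {\em shell} $(-2L,2L)\times S^{k-2}$ with the data
$$
\bar\gamma:=\Phi^*\gamma_0+(1-t_L'^2)\,ds^2,\qquad\bar y:=y_0\circ\Phi-\frac{\chi_L}{k\sqrt N}\mathbf 1.
$$
Near $|s|=2L$ these are the round data. We obtain a smooth $G$-invariant metric $\bar g$ on a manifold that is equivariantly diffeomorphic to $S^n$. On the shell, as $m\to\infty$, we have the smooth convergence
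\begin{equation}\label{limit-data}
\bar\gamma\to ds^2+\gamma^T,\quad\gamma^T:=\rho^2g_{S^{k-2}},\qquad\bar y\to\rho\,\omega,\qquad\bar f\to\rho^2+\chi_L+\mathrm{const}.
\end{equation}

From now on, norms, traces, and derivatives refer to $\bar g$. Let $\mu$ be its volume measure divided by the total volume of $g_0$. The spaces $H^{\pm1}$ are defined by $\mu$. By (\ref{limit-data}) and Laplace's method,
\begin{equation}\label{measure}
d\mu=\big(\sqrt{2/\pi}+o(1)\big)e^{-2t_L^2-\chi_L}\,ds\,d\omega\quad\text{on the shell},
\end{equation}
where $d\omega$ is the uniform probability measure. In particular, $\mu(S^n)\leq C$. We set
$$
\kappa:=\frac1{n-1},\qquad\mathcal R:=\Rm(\bar g)-\frac\kappa2\,\bar g\wedge\bar g,\qquad E:=\mathcal R[\bar g]=\Ric(\bar g)-\bar g,
$$
and define on the shell
$$
A:=\frac{\gamma^T}\rho+\sum_i\omega_ie_i,\qquad T_1:=ds^2,\qquad T_2:=\frac A{\sqrt3}.
$$

\begin{lemma}\label{lem-approx}
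For admissible parameters, $E$ and $\mathcal R$ vanish outside the shell, and
\begin{equation}\label{bounds}
|E|\leq CL^{-1/3},\qquad|\mathcal R|\leq C(1+|s|)^{-4/3},\qquad|\Rm(\bar g)|+|\nabla\mathcal R|+|\nabla E|\leq C.
\end{equation}
On the shell, $|\nabla^2s|+|\nabla T_j|\leq C$ and $\Delta s=-\psi_L+o(1)$. For $|s|\leq L$, the tensors $T_1,T_2$ are orthonormal up to $o(1)$, and
\begin{gather}
\Delta T_1=-6p^2T_1+o(1),\qquad\Delta T_2=-2T_2+o(1),\label{frame-1}\\
n^{-1/2}\tr T_j=o(1),\qquad|\nabla_XT_j|=o(1)|X|\quad\text{for } X\text{ tangent to } B,\label{frame-2}\\
\mathcal R[u]=3(1-p^2)z_2T_2-\sqrt3\,q\,(z_1T_2+z_2T_1)+o(1)|u|,\qquad z_j:=\langle u,T_j\rangle.\label{frame-3}
\end{gather}
\end{lemma}

\begin{proof}
For the limits in (\ref{limit-data}), we have
$$
\nabla\bar y_i\cdot\nabla\bar y_l=\delta_{il}-\frac1k-(1-t_L'^2)\omega_i\omega_l,\qquad
\nabla^2\bar y_i=\omega_i\Big(t_L''\,ds^2-\frac{1-t_L'^2}\rho\gamma^T\Big).
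$$
Also $\kappa\,\bar g\wedge\bar g=k^{-1}\sum_{i,l}e_i\wedge e_l+o_m(1)$, and the norm of this tensor is bounded. Put $\eta:=2\rho-(k-2)/\rho$ and $\hat\psi:=\eta t_L'+\chi_L'$. Substitution into (\ref{rm}) and (\ref{ric}) gives
\begin{align*}
\mathcal R&=\tfrac12(1-t_L'^2)A\wedge A-t_L''\,ds^2\wedge A+o_m(1),\\
E&=(\hat\psi'-1-|A|^2t_L'^2)\,ds^2-(t_L''-\hat\psi t_L'+\eta)A-\frac{1-t_L'^2}{\rho^2}\gamma^T+o_m(1).
\end{align*}
The errors are built from the $e_i$ and from tensors on $B$ that tend to zero smoothly. By (\ref{grad}), their covariant derivatives are also $o_m(1)$. Similarly, $\nabla^2s=t_L'A+o_m(1)$ and $\Delta s=-\hat\psi+o_m(1)$.

As $k\to\infty$, we have $(k-2)/\rho^2\to2$, $\eta\to4t_L$, and $\hat\psi\to\psi_L$ smoothly in $s$. Since $|\gamma^T|^2=k-2+o_m(1)$, it follows that $|A|^2=3+o(1)$ and $|\gamma^T|/\rho^2=o(1)$. The operator norm of $A$ is $o(1)$, and (\ref{grad}) gives $|\nabla T_j|\leq C$. Together with (\ref{decay}) and (\ref{cut-error}), this proves (\ref{bounds}) and (\ref{frame-3}).

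Along $B$, the derivatives of $ds^2$, $\gamma^T/\rho$, and $\omega$ in a unit direction are $\mathcal O(1/\rho)+o_m(1)$. Moreover, $\tr A=(k-2)/\rho+o_m(1)$ because $\sum_i\omega_i=0$. This gives (\ref{frame-2}). Finally, (\ref{grad}) shows that for fixed $(u_B,v)$,
$$
\Delta u=\Delta_{\bar f}u_B-Mu_B-u_BM+\sum_i(\Delta_{\bar f}v_i)e_i+o_m(1),\qquad M:=t_L'^2\,ds^2+\gamma^T.
$$
In the limit (\ref{limit-data}) we have $\Delta_{\bar f}\omega=-(k-2)\rho^{-2}\omega$ and
$$
\Delta_{\bar f}(ds^2)=-\Delta_{\bar f}\gamma^T=-2t_L'^2\rho^{-2}\big((k-2)\,ds^2-\gamma^T\big).
$$
These identities yield (\ref{frame-1}).
\end{proof}

The next lemma transfers the nondegeneracy of the profile to the operator
\begin{equation}\label{operator}
\mathcal Lu:=\Delta u+2\mathcal R[u]-\frac{\tr u}n\,\bar g.
\end{equation}

\begin{lemma}\label{lem-linear}
For admissible parameters, $\|u\|_{H^1}\leq C\|\mathcal Lu\|_{H^{-1}}$ for every smooth $G$-invariant symmetric two-tensor $u$.
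\end{lemma}

\begin{proof}
Otherwise there are parameters and invariant tensors with $\|u\|_{H^1}=1$, $\|\mathcal Lu\|_{H^{-1}}\to0$, and $L\to\infty$. We may choose $k$ and then $m$ so large along this sequence that all the terms $o(1)$ tend to zero.

{\em The components $z_j=\langle u,T_j\rangle$.} These are $G$-invariant functions, bounded in $H^1$ of the shell. For an invariant function $\varphi$ supported in the shell, integration by parts gives
$$
\int\langle\nabla u,\nabla(\varphi T_j)\rangle\,d\mu=\int\big(\nabla z_j\cdot\nabla\varphi-2\langle u,\nabla_{\nabla\varphi}T_j\rangle-\varphi\langle u,\Delta T_j\rangle\big)\,d\mu.
$$
Fix $R>0$, and let $\varphi=(\varphi_1,\varphi_2)$ be invariant, bounded in $H^1$, and supported in $|s|\leq2R$. We test $\mathcal Lu$ against $\varphi_1T_1+\varphi_2T_2$ and use (\ref{measure}) and (\ref{frame-1})--(\ref{frame-3}) to obtain
\begin{equation}\label{weak}
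\int\big(\partial_sz\cdot\partial_s\varphi+r_*^{-2}\nabla_\omega z\cdot\nabla_\omega\varphi-\mathsf Pz\cdot\varphi\big)\,w\,ds\,d\omega\to0.
\end{equation}
Write $z=\bar z(s)+z^\perp$, where $\bar z$ is the mean over $\omega$. By (\ref{weak}) with $\varphi=\varphi(s)$, every local weak limit of $\bar z$ is a solution of $\Delta_w\bar z+\mathsf P\bar z=0$ in $H^1_w$. Lemma \ref{lem-kernel} and Rellich's theorem give $\bar z\to0$ in $L^2_{\rm loc}$.

The group $S_k$ acts irreducibly on $\mathbf 1^\perp$, so it fixes no spherical harmonic of degree one or two. Thus $z^\perp$ contains only harmonics of degree at least three, on which $-r_*^{-2}\Delta_\omega\geq6k/(k-2)>6$. We take $\varphi=\zeta(s/R)^2z^\perp$ in (\ref{weak}) and use $\mathsf P<\frac{11}2$ to get
$$
\limsup\int\zeta(s/R)^2|z^\perp|^2\,w\,ds\,d\omega\leq CR^{-2}.
$$
Since $R$ is arbitrary, $z\to0$ in $L^2$ on every fixed region $|s|\leq R$. By (\ref{frame-3}) and the decay of $\mathcal R$, we conclude that $\int\langle\mathcal R[u],u\rangle\,d\mu\to0$. Testing $\mathcal Lu$ against $u$ now yields
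\begin{equation}\label{parallel}
\int\Big(|\nabla u|^2+\frac{(\tr u)^2}n\Big)d\mu\to0.
\end{equation}

{\em The remaining components.} Since $\Ric(\bar g)\geq\frac12\bar g$, Lichnerowicz's theorem gives the Poincar\'e inequality for functions with a uniform constant. Write $u=u_B+\sum_iv_ie_i$. By (\ref{grad}) and (\ref{parallel}), the difference between $v$ and its mean tends to zero in $L^2$. The mean is a multiple of $\mathbf 1$ by the $S_k$ symmetry.

Let $U$ be a fixed slab $s_*\leq s\leq s_*+1$ on which $p\geq\frac12$. On $U$, formula (\ref{grad}) gives $|u_B|\leq C|\nabla u|+o(1)|u|$, and we have $n^{-1/2}\tr u=k^{-1/2}\sum_iv_i+o(1)|u|$. Hence $u\to0$ in $L^2(U)$. Since $\mu(U)$ is bounded away from zero, the Poincar\'e inequality for $|u|$ gives $\|u\|_{H^1}\to0$, which is a contradiction.
\end{proof}

We now set up the nonlinear problem. For $g=\bar g+h$ with $|h|\leq\frac12$, let $W^c:=g^{ab}(\Gamma^c_{ab}-\bar\Gamma^c_{ab})$ be DeTurck's vector field, which we identify with a one-form by means of $g$. Define
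\begin{equation}\label{F-def}
\begin{gathered}
\mathcal F(h):=-2\Ric(g)+\mathrm{Lie}_Wg-\frac2{n-2}W\otimes W+2\lambda(h)g,\\
\lambda(h):=\kappa(\tr g^{-1}-1)-\frac{\langle h,g\rangle}{2n}.
\end{gathered}
\end{equation}
The equation $\mathcal F(h)=0$ implies (\ref{ew}) with $\theta=W/(n-2)$.

By \cite[Lemma 2.1]{Shi}, in matrix notation for a $\bar g$-orthonormal frame,
$$
-2\Ric(g)+\mathrm{Lie}_Wg=g^{ab}\nabla_a\nabla_bh-g\,\Rm(\bar g)[g^{-1}]-\Rm(\bar g)[g^{-1}]\,g+Q_0,
$$
where
\begin{multline*}
(Q_0)_{ij}=\tfrac12g^{ab}g^{cd}\big(\nabla_ih_{ca}\nabla_jh_{db}+2\nabla_ah_{jc}\nabla_dh_{ib}-2\nabla_ah_{jc}\nabla_bh_{id}\\
-2\nabla_jh_{ca}\nabla_bh_{id}-2\nabla_ih_{ca}\nabla_bh_{jd}\big).
\end{multline*}
The constant curvature part of $\Rm(\bar g)$ contributes $-2\kappa\big((\tr g^{-1})g-\bar g\big)$. With our choice of $\lambda(h)$, we arrive at
\begin{equation}\label{F-exp}
\mathcal F(h)=g^{ab}\nabla_a\nabla_bh-2\kappa h-\frac{\langle h,g\rangle}n\,g-g\,\mathcal R[g^{-1}]-\mathcal R[g^{-1}]\,g+Q,
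\end{equation}
where $Q:=Q_0-\frac2{n-2}W\otimes W$. In particular, $\mathcal F(0)=-2E$.

Every contraction in $Q_0$ pairs an index of the first factor with an index of the second factor. Moreover, $W_i=g^{ab}(\nabla_ah_{bi}-\frac12\nabla_ih_{ab})$ satisfies $|W|\leq C\sqrt n\,|\nabla h|$. Therefore $Q$ is a quadratic form in $\nabla h$ whose norm and whose derivative with respect to $h$ are bounded {\em independently of $n$}. We also note that $\mathcal R[g^{-1}]=E+\mathcal R[X]$, where $X:=g^{-1}-\bar g^{-1}=-h+\mathcal O(|h|^2)$.

\begin{lemma}\label{lem-remainder}
Let $h_1,h_2$ be smooth symmetric two-tensors, not necessarily invariant. Suppose that $|h_j|+|\nabla h_j|\leq\delta\leq\frac12$ and $|E|+\kappa\leq\delta$. Then, for admissible parameters,
\begin{equation}\label{remainder}
\|\mathcal F(h_1)-\mathcal F(h_2)-\mathcal L(h_1-h_2)\|_{H^{-1}}\leq C\delta\|h_1-h_2\|_{H^1}.
\end{equation}
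If a tensor $\varphi$ is supported in a set $U$, then
\begin{equation}\label{tail}
\Big|\int\langle\mathcal F(h_1),\varphi\rangle\,d\mu\Big|\leq C\mu(U)^{1/2}\|\varphi\|_{H^1}.
\end{equation}
\end{lemma}

\begin{proof}
For a tensor $S_{aI}$ of rank at most four, two integrations by parts give
$$
\int|\dv S|^2\,d\mu=\int\big(\nabla_aS_{bI}\nabla_bS_{aI}+S_{bI}[\nabla_a,\nabla_b]S_{aI}\big)\,d\mu.
$$
The last term is controlled by $|\Rm(\bar g)|$ and the operator norm of $\Ric(\bar g)$. Hence
\begin{equation}\label{div}
\|\dv S\|_{L^2}\leq C\|S\|_{H^1}.
\end{equation}
Put $u:=h_1-h_2$ and $X_j:=(\bar g+h_j)^{-1}-\bar g^{-1}$. By (\ref{F-exp}), the tensor on the left of (\ref{remainder}) equals
$$
X_1^{ab}\nabla_a\nabla_bu+(X_1-X_2)^{ab}\nabla_a\nabla_bh_2+\mathcal O\big(\delta(|u|+|\nabla u|)\big).
$$
We test against $\varphi$ and integrate by parts once. The first term is bounded by $\|\nabla u\|_{L^2}\|\dv(X_1\otimes\varphi)\|_{L^2}$, and the second by
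$$
\delta\big(\|\dv(X_1-X_2)\|_{L^2}\|\varphi\|_{L^2}+\|X_1-X_2\|_{L^2}\|\nabla\varphi\|_{L^2}\big).
$$
Thus (\ref{remainder}) follows from (\ref{div}). The same integration by parts gives (\ref{tail}), because $\nabla h_1$ and the lower order terms in (\ref{F-exp}) are bounded pointwise by $C$.
\end{proof}

Let $\mathcal K\cong O(k-1)$ be the stabilizer of $\mathbf 1$ in $O(k)$. It contains $S_k$. For $\Lambda>r_*+3L$, it acts on the compact part $B_\Lambda$ of the base that is enclosed by the sphere $|Y|=\Lambda$. For $h=h_B+\sum_iv_ie_i$ and $O\in\mathcal K$, let $h^O$ be the tensor over $B_\Lambda$ with the components $O^*h_B$ and $O^{-1}v\circ O$.

\begin{lemma}\label{lem-symmetry}
Fix $L$, $k$, and $\Lambda$, and regard $\mathcal F$ as a differential operator in the components $(h_B,v)$ on $B_\Lambda$. Its principal part is $\gamma^{ab}\partial_a\partial_b$, where $\gamma=\bar\gamma+h_B$. As $m\to\infty$, its coefficients converge smoothly on bounded sets of their arguments, and the limit operator commutes with $h\mapsto h^O$. The measure $\mu$ and the expressions for $|h|$ and $|\nabla h|$ also have $\mathcal K$-invariant limits.
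\end{lemma}

\begin{proof}
The principal part is read off from (\ref{F-exp}). In the representation (\ref{warped}) of $g$, we have
$$
y_i=\bar y_i+\frac{\sqrt N}2\log\Big(1+\frac{v_i}{\sqrt N}\Big)\to\bar y_i+\frac{v_i}2.
$$
Let $W_B$ be DeTurck's field of $\gamma$ relative to $\bar\gamma$. Then $W=Z+\nabla^\gamma f$, where
$$
Z=W_B+\sum_i\frac{\sqrt N\,\nabla\bar y_i}{1+v_i/\sqrt N}=W_B-\nabla\bar f-\sum_iv_i\nabla\bar y_i+\mathcal O(N^{-1/2}).
$$
Furthermore, $\lambda(h)=1-\frac3{2k\sqrt N}\sum_iv_i+\mathcal O(N^{-1})$. The terms containing $f$ in (\ref{ric}) cancel against those in $\mathrm{Lie}_Wg$. Hence the components of $-\frac12\mathcal F(h)$ converge to
\begin{gather*}
\Ric_\gamma-\sum_idy_i^2+\frac1k\Big(\sum_idy_i\Big)^2-\frac12\mathrm{Lie}_Z\gamma-\gamma,\\
-\Delta_\gamma y-Zy-2y+\frac3{2k}\Big(\sum_iv_i\Big)\mathbf 1.
\end{gather*}
These expressions involve only the scalar product of $\R^k$, the vector $\mathbf 1$, and the $\mathcal K$-symmetric limits of $\bar\gamma$, $\bar y$, and $\bar f$. The last assertion follows in the same way from (\ref{grad}).
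\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

We apply the method of continuity to
\begin{equation}\label{path}
\mathcal F(h)=(1-\tau)\mathcal F(0),\qquad\tau\in[0,1].
\end{equation}
The following lemma provides the a priori bound.

\begin{lemma}\label{lem-apriori}
There is a constant $C$ such that, for every sufficiently small $\epsilon>0$, the following holds for admissible parameters, with thresholds depending on $\epsilon$. If a smooth $G$-invariant solution of (\ref{path}) satisfies $|h|\leq\epsilon$ and $|\nabla h|\leq1$, then $|h|^2\leq\frac34\epsilon^2$ and $|\nabla h|^2\leq C\epsilon$.
\end{lemma}

\begin{proof}
We may assume that $|E|+\kappa\leq\epsilon$. Let $\mathcal D:=g^{ab}\nabla_a\nabla_b$. When (\ref{F-exp}) is paired with $h$, its second and third terms have a favourable sign. For small $\epsilon$ this gives
\begin{equation}\label{subsolution}
\mathcal D|h|^2\geq|\nabla h|^2-C|\mathcal R||h|^2-C|E||h|.
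\end{equation}

{\em The gradient.} We differentiate (\ref{path}) and commute $\nabla$ with $\mathcal D$, writing $g^{-1}=\bar g^{-1}+X$ in the curvature terms. The only traces of $\Rm(\bar g)$ that occur are $\Ric(\bar g)$ and $\dv\Rm(\bar g)$, and the latter is bounded by $2|\nabla E|$ by the Bianchi identity. Thus (\ref{bounds}) yields $|\mathcal D\nabla h|\leq C(1+|\nabla^2h|)$, and
$$
\mathcal D|\nabla h|^2\geq|\nabla^2h|^2-C(1+|\nabla^2h|)\geq-C.
$$
At a maximum point of $|\nabla h|^2+\epsilon^{-1}|h|^2$, this inequality and (\ref{subsolution}) give $|\nabla h|^2\leq C\epsilon$. Hence $|\nabla h|^2\leq C\epsilon$ everywhere. For small $\epsilon$, Lemmas \ref{lem-linear} and \ref{lem-remainder} with $h_1=h$ and $h_2=0$ now imply
\begin{equation}\label{small-L2}
\|h\|_{H^1}\leq C\sup|E|\leq CL^{-1/3}.
\end{equation}

{\em Asymptotic symmetry.} Fix $L$, $k$, and a large $\Lambda$. By Lemma \ref{lem-symmetry} and the interior $W^{2,r}$ and Schauder estimates, the components of $h$ are bounded in $C^2(B_{\Lambda+2})$ uniformly in $m$. Let $\zeta_\Lambda$ be a radial cutoff function with bounded gradient that equals $1$ on $B_{\Lambda+1}$ and is supported in $B_{\Lambda+2}$. Put
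$$
u_O:=\zeta_\Lambda(h^O-h),\qquad\bar u:=\int_{\mathcal K}u_O\,dO.
$$
The tensor $\bar u$ is $G$-invariant, and $u_O=\bar u-\bar u^O$. Therefore $\|u_O\|_{H^1}\leq2\|\bar u\|_{H^1}+o_m(1)$. We also have $|u_O|+|\nabla u_O|\leq C\sqrt\epsilon$ for large $m$.

By Lemma \ref{lem-symmetry} and (\ref{path}), $\mathcal F(h+u_O)-\mathcal F(h)=o_m(1)$ on $B_{\Lambda+1}$, uniformly in $O$, $h$, and $\tau$. The complement of $B_\Lambda$ has measure at most $k/\Lambda^2$. We split a test tensor into one part supported in $B_{\Lambda+1}$ and another part supported outside $B_\Lambda$, and apply (\ref{tail}) to the latter. Together with (\ref{remainder}), this gives
$$
\|\mathcal Lu_O\|_{H^{-1}}\leq C\sqrt\epsilon\,\|\bar u\|_{H^1}+C\sqrt k/\Lambda+o_m(1).
$$
We average over $O$ and apply Lemma \ref{lem-linear} to $\bar u$. For small $\epsilon$, we obtain $\|\bar u\|_{H^1}\leq C\sqrt k/\Lambda+o_m(1)$.

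The restriction of $\bar u$ to the shell does not depend on $\Lambda$, so it tends to zero in $L^2$ as $m\to\infty$. The base of the shell is a fixed manifold, on which the components of $\bar u$ are uniformly Lipschitz and $\mu$ has a positive limiting density. Hence $\bar u\to0$ uniformly on the shell. Consequently, $|h|$ is a function of $s$ alone there, up to $o_m(1)$.

{\em The region $|s|\leq R$.} Let $R$ be a large absolute constant, to be chosen in the next step. Suppose that $|h|>\epsilon/2$ at a point with $s=s_*\in[-R,R]$. By the previous step and the gradient bound, $|h|\geq\epsilon/4$ on the entire slab $|s-s_*|\leq\epsilon/8$ once $m$ is large. By (\ref{measure}), the measure of this slab is bounded below in terms of $\epsilon$ and $R$ only. This contradicts (\ref{small-L2}) for large $L$. Thus $|h|\leq\epsilon/2$ for $|s|\leq R$.

{\em The outer region.} On $R\leq|s|\leq2L$, define
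$$
H:=\frac{\epsilon^2}2\Big(1-\big(R/|s|\big)^{1/4}\Big).
$$
By Lemma \ref{lem-approx}, we have $\mathcal D|s|\leq-|s|$ there if $R$ is large. Since $H$ is increasing and concave in $|s|$, (\ref{subsolution}) and (\ref{bounds}) give
$$
\mathcal D(|h|^2-H)\geq\frac{\epsilon^2}8\big(R/|s|\big)^{1/4}-C\epsilon^2|s|^{-4/3}-C\epsilon L^{-1/3}>0,
$$
provided that $R$ is large and $L$ is large in terms of $\epsilon$.

We extend $H$ continuously by a constant to the two round components outside the shell. There $\mathcal D|h|^2\geq0$, so the maximum of $|h|^2$ over each of them is attained on its boundary. Hence the maximum of $|h|^2-H$ outside $\{|s|<R\}$ is attained at $|s|=R$ or at $|s|=2L$. The second alternative is impossible, because the derivative of $|h|^2-H$ with respect to $|s|$ jumps upward at $|s|=2L$. We conclude that $|h|^2\leq\frac14\epsilon^2+\frac12\epsilon^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-main}]
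Fix a small $\epsilon$, then a large $L$, and let $k\geq k_0(L)$ and $m\geq m_0(L,k)$. Let $I$ be the set of $\tau\in[0,1]$ for which (\ref{path}) has a smooth $G$-invariant solution with $|h|\leq\epsilon$ and $|\nabla h|\leq1$. It contains $0$.

The set $I$ is closed. Indeed, (\ref{F-exp}) is a diagonal elliptic system with Lipschitz coefficients and bounded lower order terms. The $W^{2,r}$ and Schauder estimates on the fixed manifold $S^n$ therefore bound all derivatives of $h$.

The set $I$ is also open. By Lemma \ref{lem-apriori}, both inequalities in its definition are strict. By Lemma \ref{lem-remainder},
$$
\|D\mathcal F(h)u-\mathcal Lu\|_{H^{-1}}\leq C\sqrt\epsilon\,\|u\|_{H^1},
$$
so $D\mathcal F(h)$ is injective on invariant tensors by Lemma \ref{lem-linear}. It is homotopic to $\Delta-1$ through $G$-equivariant elliptic operators, and hence has index zero on the invariant H\"older spaces. The implicit function theorem applies.

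Thus $1\in I$. By Proposition \ref{prop-ew}, the metric $g=\bar g+h$ is conformal to a $G$-invariant Einstein metric $\hat g$ with positive Einstein constant.

It remains to show that $\hat g$ is not round. Suppose that it has constant curvature, normalized to $1$, and let $r=(r_1,\dots,r_k)$ be the radii of its fibres over $B$. By (\ref{rm}),
$$
\hat g(\nabla r_i,\nabla r_l)=\delta_{il}-r_ir_l,
$$
with gradients taken for $\hat g$. This Gram matrix has rank at most $\dim B=k-1$. Hence $|r|=1$, the rank equals $k-1$, and $r:B\to S^{k-1}$ is an immersion.

Consider the curve in the shell along which $\omega$ is the positive unit multiple of $(k-1,-1,\dots,-1)$. On this curve $r_2=\dots=r_k$ by symmetry, so $r_1/r_2$ must be strictly monotone in $s$. On the other hand, this ratio is conformally invariant, and for $|s|\leq L$,
$$
\sqrt N\log\frac{r_1}{r_2}=y_1-y_2=\sqrt{\frac k{k-1}}\,\big(r_*+t(s)\big)+\mathcal O(\epsilon)+o_m(1).
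$$
Since the fixed function $t$ is not monotone, this is a contradiction for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-density}]
We may assume that $k_0\geq3$. Fix $K>k_0$. Theorem \ref{theorem-main} applies to all but finitely many even $n$ for which $n+1$ has a prime divisor $\ell\in[k_0,K]$. By the Chinese remainder theorem, the even integers without this property have relative density $\prod_\ell(1-1/\ell)$, where the product runs over the primes in $[k_0,K]$. This product tends to zero as $K\to\infty$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop-profile}}\label{appendix}

For $b\in(0,1)$, consider the solution of (\ref{ode}) with
$$
t(0)=\psi(0)=0,\qquad p(0)=-b.
$$
It is odd, and it exists as long as $p$ remains bounded. By (\ref{ode-p}),
\begin{equation}\label{monotone}
(wq)'=-3wp(1-p^2),\qquad\mathcal H'=2\psi q^2,\qquad\mathcal H:=q^2-\tfrac32(1-p^2)^2.
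\end{equation}
For $s>0$ we have $\psi\geq s$, and $wq$ increases from zero while $p<0$. Hence $p$ increases and crosses zero at some $s_1>0$.

Let $\mathcal U$ be the set of $b$ for which $q$ vanishes at some $s>0$ before $p$ reaches $1$. Let $\mathcal V$ be the set of $b$ for which $p$ reaches $1$ first. The two events cannot occur simultaneously, since this would imply $p\equiv1$. Both are transversal, so $\mathcal U$ and $\mathcal V$ are disjoint open sets.

As $b\to0$, the solution approaches the limiting solution $(0,s)$. The function $q/b$ converges locally in $C^1$ to the solution of $x''-sx'+2x=0$ with $x(0)=0$ and $x'(0)=3$, namely
$$
x(s)=3\Big(s-\frac{s^3}6-\frac{s^5}{120}-\cdots\Big).
$$
All its nonzero coefficients after the first are negative, so $x$ changes sign on $(0,\infty)$. Hence $b\in\mathcal U$ for small $b$.

For $b$ close to $1$, we have $\mathcal H(0)\geq-\frac14$, and $p<-\frac12$ on $[0,1]$ by continuous dependence. While $p$ crosses $[-\frac12,0]$, we then have $\psi\geq1$ and $q\geq\frac12$. Thus $\mathcal H$ gains $2\int\psi q\,dp\geq\frac12$. Afterwards $q^2\geq\mathcal H\geq\frac14$, so that $b\in\mathcal V$.

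By connectedness, some $b\in(0,1)$ belongs to neither set. The corresponding solution is global, with $q>0$ and $p<1$ on $(0,\infty)$. Since $p$ is bounded, $wq$ decreases to zero on $(s_1,\infty)$. Therefore
\begin{equation}\label{integral}
q(s)=\frac3{w(s)}\int_s^\infty wp(1-p^2)\,ds'.
\end{equation}
If the limit of $p$ were less than $1$, then (\ref{integral}) and $\psi\leq4s$ would give $q\geq c/s$ for large $s$, which is impossible. Hence $p\to1$ and $\psi/s\to4$.

It follows from (\ref{integral}) that $q\leq6(1-p)/\psi$ for $s>s_1$. Thus $1-p$ changes on $[s,s+1]$ by a factor that tends to one. Restricting the integral in (\ref{integral}) to this interval gives the matching lower bound, and we obtain $sq/(1-p)\to\frac32$. This proves (\ref{decay}).

It remains to bound $q$. On $[0,s_1]$, the angle $\vartheta:=\arctan\big(q/(\sqrt3|p|)\big)$ runs from $0$ to $\pi/2$, and $\vartheta'\leq\sqrt3+\psi/2$ by (\ref{ode-p}). Since $ds\leq d\psi$, we have
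$$
\frac\pi2\leq\sqrt3\,\psi(s_1)+\frac14\psi(s_1)^2,
$$
whence $\psi(s_1)>\frac45$. As $q'>0$ on $[0,s_1]$, the maximum $\bar q$ of $q$ is attained at some $\bar s>s_1$. At this point $\psi\bar q=3p(1-p^2)$, and
$$
\psi>\frac45+\bar s-s_1\geq\frac45+\frac p{\bar q}.
$$
Therefore $\frac45\bar q<2p-3p^3\leq\frac{4\sqrt2}9<\frac{16}{25}$, which gives $\bar q<\frac45$. \qed

\begin{thebibliography}{99}

\bibitem{Besse} A.L. Besse, {\em Einstein Manifolds} (Springer, Berlin, 1987).

\bibitem{Bohm} C. B\"ohm, Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces, Invent. Math. {\bf 134} (1998) 145--176.

\bibitem{BK} J.-P. Bourguignon and H. Karcher, Curvature operators: pinching estimates and geometric examples, Ann. Sci. \'Ecole Norm. Sup. {\bf 11} (1978) 71--92.

\bibitem{BGK} C.P. Boyer, K. Galicki, and J. Koll\'ar, Einstein metrics on spheres, Ann. of Math. {\bf 162} (2005) 557--580.

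\bibitem{BH} T. Buttsworth and L. Hodgkinson, Computationally-assisted proof of a novel $O(3)\times O(10)$-invariant Einstein metric on $S^{12}$, arXiv:2412.01184.

\bibitem{CP} D.M.J. Calderbank and H. Pedersen, Einstein--Weyl geometry, in {\em Surveys in Differential Geometry VI} (International Press, Boston, 1999), pp. 387--423.

\bibitem{Chi} H. Chi, Positive Einstein metrics with $S^{4m+3}$ as the principal orbit, Compos. Math. {\bf 160} (2024) 1004--1040.

\bibitem{FH} L. Foscolo and M. Haskins, New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$, Ann. of Math. {\bf 185} (2017) 59--130.

\bibitem{Gauduchon} P. Gauduchon, La 1-forme de torsion d'une vari\'et\'e hermitienne compacte, Math. Ann. {\bf 267} (1984) 495--518.

\bibitem{HS} W.-Y. Hsiang and I. Sterling, Minimal cones and the spherical Bernstein problem. III, Invent. Math. {\bf 85} (1986) 223--247.

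\bibitem{Jensen} G.R. Jensen, Einstein metrics on principal fibre bundles, J. Differential Geom. {\bf 8} (1973) 599--614.

\bibitem{LST} Y. Liu, T. Sano, and L. Tasin, Infinitely many families of Sasaki--Einstein metrics on spheres, arXiv:2203.08468.

\bibitem{Lott} J. Lott, Some geometric properties of the Bakry--\'Emery--Ricci tensor, Comment. Math. Helv. {\bf 78} (2003) 865--883.

\bibitem{NW} J. Nienhaus and M. Wink, Einstein metrics on the ten-sphere, arXiv:2303.04832.

\bibitem{PS} D.E. Pelinovsky and S. Sobieszek, Morse index for the ground state in the energy supercritical Gross--Pitaevskii equation, arXiv:2112.08214.

\bibitem{QWZ} Z. Qin, T. Wang, and X. Zhou, Chern's spherical Bernstein problem in odd dimensions, arXiv:2612.11652.

\bibitem{SSS} O.C. Schn\"urer, F. Schulze, and M. Simon, Stability of Euclidean space under Ricci flow, Comm. Anal. Geom. {\bf 16} (2008) 127--158.

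\bibitem{Shi} W.-X. Shi, Deforming the metric on complete Riemannian manifolds, J. Differential Geom. {\bf 30} (1989) 223--301.

\bibitem{Simon} B. Simon, Sturm oscillation and comparison theorems, in {\em Sturm--Liouville Theory} (Birkh\"auser, Basel, 2005), pp. 29--43.

\bibitem{Tod} K.P. Tod, Compact 3-dimensional Einstein--Weyl structures, J. London Math. Soc. {\bf 45} (1992) 341--351.

\bibitem{Tomter} P. Tomter, The spherical Bernstein problem in even dimensions and related problems, Acta Math. {\bf 158} (1987) 189--212.

\bibitem{Zhang} Y. Zhang, Minimal products via weighted spheres, arXiv:2609.24886.

\bibitem{Ziller} W. Ziller, Homogeneous Einstein metrics on spheres and projective spaces, Math. Ann. {\bf 259} (1982) 351--358.

\end{thebibliography}
\end{document}
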